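\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newtheorem{ex}{Example}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[P\'olya and Cwikel--Lieb--Rozenblum in large dimension]
{The P\'olya and Cwikel--Lieb--Rozenblum inequalities in large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given an open subset of $\R^n$ of finite volume, we compare the eigenvalues of the Laplacian, with or without weights, to the values predicted by Weyl's law. We prove that P\'olya's conjecture holds up to a factor $1+Cn^{-1/4}$ in the counting function, for both boundary conditions, for every domain and at every energy. The classical bounds lose a factor tending to $e$ in the Dirichlet case and a factor $(n+2)/2$ in the Neumann case. We also prove that the best constant in the Cwikel--Lieb--Rozenblum inequality, and hence in every Lieb--Thirring inequality, is asymptotic to the semiclassical constant as $n\to\infty$.
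\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge2$, be an open set of finite volume, and let $\rho$ and $\sigma$ be bounded positive measurable functions on $\Omega$. The Neumann eigenvalues associated with these weights are
$$\mu_k(\rho,\sigma)=\inf_{E}\ \sup_{\psi\in E\setminus\{0\}}\frac{\int_\Omega|\nabla\psi|^2\sigma}{\int_\Omega|\psi|^2\rho},\qquad k\ge0,$$
where $E$ runs over the $(k+1)$-dimensional subspaces of $H^1(\Omega)$. The Dirichlet eigenvalues $\lambda_k(\rho,\sigma)$, $k\ge1$, are obtained by letting $E$ run over the $k$-dimensional subspaces of $H^1_0(\Omega)$. When $\rho=\sigma=1$ we write $\mu_k(\Omega)$ and $\lambda_k(\Omega)$.

\smallskip
Set $c_n=(2\pi)^{-n}\omega_n$, where $\omega_n$ is the volume of the unit ball. P\'olya conjectured that Weyl's asymptotic formula gives a bound at every index:
\begin{equation}\label{polya}
c_n|\Omega|\,\mu_k(\Omega)^{n/2}\ \le\ k\ \le\ c_n|\Omega|\,\lambda_k(\Omega)^{n/2}.
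\end{equation}
This is known for tiling domains \cite{Po}, for $k\le2$ (see \cite{BH} and its references), and for some special domains such as the disc \cite{FLPS}. For a general domain, Berezin \cite{Be} and Li and Yau \cite{LY} in the Dirichlet case, and Kr\"oger \cite{Kr} in the Neumann case, obtained
\begin{equation}\label{classical}
k\le\Big(1+\frac2n\Big)^{n/2}c_n|\Omega|\,\lambda_k(\Omega)^{n/2},\qquad c_n|\Omega|\,\mu_k(\Omega)^{n/2}\le\frac{n+2}2\,k.
\end{equation}
There are many refinements, such as \cite{Me,FLP}, whose gain disappears as $k\to\infty$. We know of no improvement of the constants in \eqref{classical} that is uniform in $k$ and $\Omega$.

\smallskip
Colbois and El Soufi \cite{CE2} extended bounds of Kr\"oger type to weighted problems, with unspecified dimensional constants. They asked which constraints on the weights bound the eigenvalues, and what the extremal values are. For the Witten Laplacian, where $\rho=\sigma$, Kr\"oger's bound holds under the constraint $\rho\le1$ (see \cite{BMO}). For a mass density $\rho$, the basic lower bound is the Cwikel--Lieb--Rozenblum inequality \cite{Cw,Li,Ro}. It states that, for $n\ge3$ and $V\ge0$, the number $N(V)$ of negative eigenvalues of $-\Delta-V$ on $\R^n$ satisfies
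\begin{equation}\label{clr}
N(V)\le R_n\,c_n\int_{\R^n}V^{n/2}.
\end{equation}
We denote by $R_n$ the best constant. One has $R_n>1$ (see \cite{GGM,FLW}), while the best upper bounds we know of \cite{HKRV,CR} stay above $5$ in large dimension.

\smallskip
All these inequalities are weaker than Weyl's law suggests, and the loss persists, or even grows, with the dimension. This raises three questions.
\begin{enumerate}
\item Is the loss in the lower bounds, for $\lambda_k(\Omega)$ and for $\lambda_k(\rho,1)$, really there when $n$ is large?
\item Is the loss in Kr\"oger's upper bound really there?
\item How far can the extremal eigenvalues be from the Weyl values?
\end{enumerate}
We show that the loss disappears in every case as $n\to\infty$. Throughout the paper, $C$ denotes an absolute constant which may change from line to line.

\smallskip
Section \ref{prelim} contains the tool common to all the proofs (Proposition \ref{homog}). It says that, in large dimension, the eigenvalue distribution of a weight truncated to a ball of frequencies is almost homogeneous under dilations, however irregular the weight may be. This allows us to differentiate sharp inequalities for convex means of eigenvalues. The classical arguments lose a constant at exactly this point, where they pass from means to individual eigenvalues.

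\smallskip
Question (1) is treated in Section \ref{below}. We prove (Theorem \ref{dirichlet}) that, for every $\Omega$ and every $k$,
\begin{equation}\label{introD}
k\le\big(1+Cn^{-1/4}\big)\,c_n|\Omega|\,\lambda_k(\Omega)^{n/2}.
\end{equation}
We then turn to arbitrary densities and prove (Theorem \ref{thmclr}) that
\begin{equation}\label{introC}
\lim_{n\to\infty}R_n=1.
\end{equation}
It follows that all the Lieb--Thirring constants are asymptotically semiclassical (Corollary \ref{lt}). For moments of order $\gamma\ge3/2$ they are exactly semiclassical, by a theorem of Laptev and Weidl \cite{LW}. For the sum of the eigenvalues, $\gamma=1$, the Lieb--Thirring conjecture predicts the same when $n\ge3$. In that case the known dimension-free bounds (see \cite{FHJN,CR}) are lifted from dimension one, a method which cannot give a factor below $2/\sqrt3$.

\smallskip
Question (2) is treated in Section \ref{above}. For every weight $\rho\le1$ and every $k$ we obtain (Theorems \ref{explicit} and \ref{neumann})
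\begin{equation}\label{introN}
c_n\,\mu_k(\rho,\rho)^{n/2}\int_\Omega\rho\ \le\ \min\Big\{\frac{3(n+2)}{n+4},\ 1+Cn^{-1/4}\Big\}\,k.
\end{equation}
The first constant is less than $3$, and it improves on Kr\"oger's for every $n\ge3$. With $\rho=1$, the second gives the Neumann counterpart of \eqref{introD}.

\smallskip
Section \ref{extremal} deals with Question (3), and Section \ref{examples} with sharpness. We do not prove \eqref{polya} itself in any fixed dimension, and we do not claim that the exponent $1/4$ is optimal.

\smallskip
Several ingredients are classical. The frequency truncations and the trace bounds from which we start go back to Berezin, Kr\"oger and Laptev \cite{La}. The commutator computation of Section \ref{prelim} is in the spirit of the trace identities of Harrell and Stubbe \cite{HS,St}. The splitting of a potential according to its levels goes back to Cwikel \cite{Cw}.

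\section{Preliminary results}\label{prelim}

We write $D=-i\nabla$, and $\B$ for the closed unit ball of $\R^n$. For a bounded self-adjoint operator $X$, we denote by $\nu(X)$ the dimension of its positive spectral subspace.

Let $w\in L^1\cap L^\infty(\R^n)$ be real, and let $\hat w(q)=\int w(x)e^{-iq\cdot x}dx$. To a bounded, compactly supported function $p(\xi,\eta)$ we associate the operator $B[p]$ on $L^2(\R^n)$ with kernel
$$(2\pi)^{-n}\,p(\xi,\eta)\,\hat w(\xi-\eta).$$
It is self-adjoint if $p$ is real and symmetric. If $p=\alpha(\xi)\alpha(\eta)$ with $\alpha$ real, then $B[p]$ is the operator $\alpha(D)w\,\alpha(D)$ written in Fourier variables, and its trace is $(2\pi)^{-n}\int w\int\alpha^2$. Plancherel's formula gives
\begin{equation}\label{plancherel}
\|B[p]\|_\HS^2\le(2\pi)^{-n}\int w^2\ \cdot\ \sup_q\int|p(\xi,\xi-q)|^2d\xi.
\end{equation}
On $\B\times\B$ we use the function
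$$r=n(1-\xi\cdot\eta)=\frac n2\Big((1-|\xi|^2)+(1-|\eta|^2)+|\xi-\eta|^2\Big).$$

\begin{lemma}\label{lens}
If $p$ is supported in $\B\times\B$ and $|p|\le M(1+r)^2$, then
$$\|B[p]\|_\HS^2\le CM^2c_n\int w^2.$$
\end{lemma}

\begin{proof}
Fix $q=\xi-\eta$ and put $\zeta=(\xi+\eta)/2$. On $\B\times\B$ we have $|\zeta|^2+|q|^2/4\le1$. Hence
$$r=n\big(1-|\zeta|^2+|q|^2/4\big)\le2n(1-|\zeta|^2)\le-4n\log|\zeta|.$$
For the uniform probability measure on $\B$, the variable $-n\log|\zeta|$ has the exponential law of mean $1$. The integral of $(1+r)^4$ with respect to $\zeta$ is therefore at most $C\omega_n$, and \eqref{plancherel} applies.
\end{proof}

Since $|\xi-\eta|^2\le2r/n$, the lemma shows that $B[p]$ almost commutes with multiplication by $\xi$. This is how the dimension enters.

We say that $p$ is \emph{$M$-admissible} if it is real, symmetric, of class $C^1$, supported in $\B\times\B$, and satisfies there
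$$|p|+n^{-1}|\nabla p|\le M(1+r).$$
For any function $p$ of one or two frequency variables, we denote by $p_t$ its composition with the dilation of ratio $e^{-t/n}$. A change of variables shows that $B[p_t]$, for the weight $w$, is unitarily equivalent to $B[p]$ for the weight $w(e^{-t/n}\,\cdot)$. The integrals of the latter weight are multiplied by $e^t$.

\begin{prop}\label{homog}
Let $p$ be $M$-admissible and $B_t=B[p_t]$. Let $F\in C^2(\R)$ satisfy $F(0)=F'(0)=0$. Then
$$\Big|\frac d{dt}\tr F(B_t)-\tr F(B_t)\Big|\le\frac{CM^2}{\sqrt n}\,\|F''\|_\infty\;e^t c_n\int w^2.$$
\end{prop}

\begin{proof}
By the scaling just described we may take $t=0$. Write $B=B_0$ and $m=M^2c_n\int w^2$. The map $t\mapsto B_t$ is $C^1$ for the Hilbert--Schmidt norm. Approximating $F''$ uniformly by polynomials on an interval that contains the spectra, we see that the derivative in the statement equals $\tr(F'(B)\dot B)$. We also see that it suffices to treat polynomials $F$, with $\|F''\|_\infty$ taken over that interval. All kernels below are supported in a fixed ball, so multiplication by $\xi_i$ acts as a bounded operator.

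Set
$$S_i=B\big[(\partial_{\xi_i}+\partial_{\eta_i})p\big],\qquad Z=B\big[(\xi-\eta)\cdot(\nabla_\xi-\nabla_\eta)p\big].$$
Since $n\dot B=-B[\xi\cdot\nabla_\xi p+\eta\cdot\nabla_\eta p]$, we have
\begin{equation}\label{bdot}
\dot B=-\frac1{2n}\sum_{i=1}^n(\xi_iS_i+S_i\xi_i)-\frac1{2n}Z.
\end{equation}
Lemma \ref{lens} and the inequality $|\xi-\eta|^2\le2r/n$ give
\begin{equation}\label{norms}
\begin{gathered}
\|B\|_\HS^2\le Cm,\qquad\|Z\|_\HS^2\le Cnm,\\
\sum_i\|S_i\|_\HS^2\le Cn^2m,\qquad\sum_i\|[\xi_i,B]\|_\HS^2\le\frac{Cm}n.
\end{gathered}
\end{equation}

Take an orthonormal basis of eigenvectors of $B$, with eigenvalues $\beta_j$. Let $F[\beta_j,\beta_l]$ be the divided difference of $F$, equal to $F'(\beta_j)$ if $\beta_j=\beta_l$. For $h\in\R^n$, the operator $B^h=B[p(\cdot+h,\cdot+h)]$ is conjugate to $B$ by a translation in $\xi$. Therefore
$$\tr\big(\xi_iF(B^h)\big)=\tr\big((\xi_i-h_i)F(B)\big).$$
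Differentiating with respect to $h_i$ at $h=0$ yields
\begin{equation}\label{exact}
\sum_{j,l}F[\beta_j,\beta_l]\,(\xi_i)_{jl}(S_i)_{lj}=-\tr F(B).
\end{equation}
On the other hand,
$$\frac12\tr\big(F'(B)(\xi_iS_i+S_i\xi_i)\big)=\sum_{j,l}\frac{F'(\beta_j)+F'(\beta_l)}2\,(\xi_i)_{jl}(S_i)_{lj}.$$
Both series converge absolutely, because $B\xi_i$ and $S_i$ are Hilbert--Schmidt. Their coefficients differ by at most $\|F''\|_\infty|\beta_j-\beta_l|$, and $|\beta_j-\beta_l||(\xi_i)_{jl}|=|[\xi_i,B]_{jl}|$. Summing over $i$ and using \eqref{bdot} and \eqref{exact}, we get
$$\big|\tr(F'(B)\dot B)-\tr F(B)\big|\le\frac{\|F''\|_\infty}n\Big(\sum_i\|[\xi_i,B]\|_\HS\|S_i\|_\HS+\|B\|_\HS\|Z\|_\HS\Big).$$
By \eqref{norms} and the Cauchy--Schwarz inequality, the bracket is at most $C\sqrt n\,m$.
\end{proof}

We will also need a qualitative version. Let $u$ denote both the function $n\log|\xi|$ and the operator $n\log|D|$. The image of the measure $(2\pi)^{-n}d\xi$ under this function is $c_ne^u\,du$.

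\begin{cor}\label{qual}
Let $\gamma:\R\to[0,\infty)$ be continuous, constant near $-\infty$ and zero near $+\infty$. Let $F$ be continuous and zero near $0$, and let $T,R>0$. Set $A_a=\gamma(u-a)\,w\,\gamma(u-a)$. Then, as $n\to\infty$,
$$\big|e^{-t}\tr F(A_{a+t})-\tr F(A_a)\big|\le o(1)\,c_ne^a\int w,$$
uniformly with respect to $a\in\R$, $0\le t\le T$ and $w\in L^1(\R^n)$ with $0\le w\le R$.
\end{cor}

\begin{proof}
After translating $\gamma$ and scaling, we may assume that $\gamma=0$ on $[-1,\infty)$ and that $a=0$. The spectra then lie in a fixed interval.

If $\gamma$ and $F$ are smooth, then $\gamma(n\log|\xi|)\gamma(n\log|\eta|)$ is $M$-admissible with $M$ independent of $n$, and we integrate Proposition \ref{homog}.

In general, first replace $F$ by a smooth function $F_1$ with $|F-F_1|\le\delta y^2$ on that interval. Then approximate $\gamma$ uniformly by smooth functions of the same kind, and use
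$$|\tr F_1(A)-\tr F_1(A')|\le\|F_1''\|_\infty\big(\|A\|_\HS+\|A'\|_\HS\big)\|A-A'\|_\HS.$$
By Lemma \ref{lens}, both errors are arbitrarily small multiples of $c_n\int w$, uniformly in $n$.
\end{proof}

Finally, we fix a convex function $\Phi\in C^2(\R)$ with $\Phi=0$ on $(-\infty,-1]$ and $\Phi'=1$ on $[0,\infty)$. It satisfies
\begin{equation}\label{Phi}
z_+\le\Phi(z)\le(1+z)_+,\qquad0\le(1+z)\Phi'(z)-\Phi(z)\le1.
\end{equation}

\section{Bounding the eigenvalues from below}\label{below}

\subsection{The Dirichlet Laplacian}

\begin{thm}\label{dirichlet}
For every open set $\Omega\subset\R^n$ of finite volume and every $k\ge1$,
$$k\le\big(1+Cn^{-1/4}\big)\,c_n|\Omega|\,\lambda_k(\Omega)^{n/2}.$$
\end{thm}

\begin{proof}
In view of \eqref{classical}, we may assume that $n$ is large. Scale $\Omega$ so that $\lambda_k(\Omega)=\lambda:=1-8/n$. Put
$$w=\one_\Omega,\qquad W=c_n|\Omega|\lambda^{n/2},\qquad\theta=n^{-1/4}.$$
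Note that $c_n\int w^2\le CW$.

Fix a nondecreasing $C^1$ function $\chi$ with $\chi=0$ on $(-\infty,-2]$, $\chi(y)=\sqrt y$ for $y\ge1$, and $\chi(y)^2\ge y$ everywhere. Let
$$\alpha(\xi)=\chi\Big(\frac n2(1-|\xi|^2)-2\Big).$$
The function $\alpha(\xi)\alpha(\eta)$ is $C$-admissible. The corresponding operator $B_t$ has the same nonzero eigenvalues as $\one_\Omega\,\alpha_t(D)^2\,\one_\Omega$.

We have $\alpha_t^2\ge\frac n2(1-e^{-2t/n}|\xi|^2)-2$. Testing on the span of the first $k$ Dirichlet eigenfunctions, we find that $B_t$ has at least $k$ eigenvalues greater than or equal to
$$K_t=\frac n2\big(1-\lambda e^{-2t/n}\big)-2.$$
Here $K_0=2$ and $K_t'=\lambda e^{-2t/n}$.

For $0\le t\le\log n$, set $\theta_t=\theta e^{t/4}\le1$ and
$$F_t(y)=\theta_t\,\Phi\Big(\frac{y-K_t}{\theta_t}\Big),\qquad G(t)=\tr F_t(B_t).$$
The function $F_t$ vanishes for $y\le1$, and $|F_t''|\le C/\theta_t$. By \eqref{Phi},
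$$\partial_tF_t(y)\le-\Big(K_t'-\frac{\theta_t}4\Big)\Phi'\Big(\frac{y-K_t}{\theta_t}\Big).$$
The factor $K_t'-\theta_t/4$ is positive, and $\Phi'$ equals $1$ at each of the $k$ eigenvalues found above. Proposition \ref{homog} therefore gives
$$G'(t)\le G(t)-\Big(K_t'-\frac{\theta_t}4\Big)k+C\theta e^{3t/4}W.$$
Multiply by $e^{-t}$ and integrate over $[0,\log n]$. Since $G\ge0$, we obtain
$$(1-C\theta)\,k\le G(0)+C\theta W.$$

It remains to bound $G(0)$. We have $F_0(y)\le(y-2+\theta)_+$, and this function is convex and vanishes at $0$. Apply Jensen's inequality to each eigenfunction of $\one_\Omega\,\alpha(D)^2\,\one_\Omega$, and then Bessel's inequality. This gives Berezin's bound
\begin{align*}
G(0)&\le\frac{|\Omega|}{(2\pi)^n}\int(\alpha^2-2+\theta)_+\,d\xi
=\frac{|\Omega|}{(2\pi)^n}\int\frac n2\Big(\lambda+\frac{2\theta}n-|\xi|^2\Big)_+d\xi\\
&=\frac n{n+2}\,c_n|\Omega|\Big(\lambda+\frac{2\theta}n\Big)^{1+n/2}\le(1+C\theta)W.\qedhere
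\end{align*}
\end{proof}

\subsection{Arbitrary mass densities}

\begin{thm}\label{thmclr}
The best constant $R_n$ in \eqref{clr} tends to $1$ as $n\to\infty$. In particular, there is a sequence $\eps_n\to0$ such that, for every $\Omega\subset\R^n$ with $n\ge3$, every density $\rho$ and every $k\ge1$,
$$k\le(1+\eps_n)\,c_n\,\lambda_k(\rho,1)^{n/2}\int_\Omega\rho^{n/2}.$$
\end{thm}

The new difficulty is that $V$ may take values of all sizes. We will split both $V$ and $-\Delta$ into bands of bounded width on a logarithmic scale, and apply Corollary \ref{qual} twice in each band.

\smallskip
\noindent\textit{Notation.} By monotone approximation we may assume that $V$ is bounded and compactly supported. Put
$$U=\frac n2\log V\in[-\infty,\infty),\qquad W=c_n\int V^{n/2}=c_n\int e^U.$$
Let $\tau$ be the image under $U$ of the measure $c_ne^Udx$, so that $\tau(\R)=W$. The mass near the level $a$ is measured by
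$$\mathcal E(a)=\int e^{-|t-a|/4}\,d\tau(t).$$
We write $[t]_b^c=\min(\max(t,b),c)$.

Fix $\eps\in(0,1/100)$, define $K$ by $e^{-K/2}=\eps/10$, and fix $L\ge10K$. We denote by $C_\eps$ a constant depending only on $\eps$. We denote by $o(1)$ a quantity which tends to zero as $n\to\infty$, for fixed $\eps$ and $L$, uniformly in $V$ and $a$. Finally, let
$$\vartheta=\frac{n-12\eps}{n+6\eps}.$$

\begin{lemma}[splitting into bands]\label{bands}
For $n$ large in terms of $\eps$ and $L$, and for every set $\mathcal A=a_0+L\mathbb Z$,
$$N(\vartheta V)\le\sum_{a\in\mathcal A}\nu\Big([U-a]_0^{L-2K}-[u-a]_{2K}^L+3\eps\Big)+C_\eps\sum_{a\in\mathcal A}\mathcal E(a).$$
\end{lemma}

\begin{proof}
Let
$$\ell(t)=\frac n2\Big(e^{\frac2n[t]_0^L}-1\Big).$$
For large $n$ we have $0\le\ell(t)-[t]_0^L\le\eps$. Moreover, by telescoping,
$$\sum_{a\in\mathcal A}e^{2a/n}\ell(t-a)=\frac n2e^{2t/n}.$$
Introduce
\begin{gather*}
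s_0(t)=\min(1,e^{t/2})\,\one_{t<2K},\qquad s_1(t)=\min(1,e^{(L-t)/2})\,\one_{t>L-2K},\\
\kappa=\ell+\eps s_0,\qquad v=\ell-2\eps s_1\ge0.
\end{gather*}
Summing geometric series, we find $\sum_ae^{2a/n}s_i(t-a)\le3e^{2t/n}$ for $i=0,1$. Hence, as quadratic forms on $H^1(\R^n)$,
$$\Big(\frac n2-6\eps\Big)V-\Big(\frac n2+3\eps\Big)|D|^2\le\sum_{a\in\mathcal A}e^{2a/n}\big(v(U-a)-\kappa(u-a)\big).$$
It follows that $N(\vartheta V)\le\sum_a\nu\big(v(U-a)-\kappa(u-a)\big)$.

We now remove the two edges of each band. To lighten the notation we take $a=0$. The general case only multiplies the frequency integrals by $e^a$. We will use twice the following elementary fact: if $X\ge0$ and $Y>0$, then
\begin{equation}\label{bs}
\nu(X-Y)\le\tr\big(Y^{-1/2}XY^{-1/2}\big).
\end{equation}

\smallskip
\noindent\textit{The lower edge.} Let $b(t)=\eps\min(1,e^{(L-t)/2})\one_{t>0}$. Write $\psi=\psi_0+\psi_1$, where $\psi_0=\one_{u<2K}\,\psi$. With $v$ and $b$ evaluated at $U$, and with $v^2/b=0$ where $v=0$, we have
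$$\langle v\psi,\psi\rangle\le\langle(v+v^2/b)\psi_0,\psi_0\rangle+\langle(v+b)\psi_1,\psi_1\rangle.$$
The operator $\kappa(u)$ commutes with this splitting. On the second component it coincides with $\kappa_1(u):=\ell(\max(u,2K))$. By \eqref{bs},
$$\nu\big(v(U)-\kappa(u)\big)\le\nu\big((v+b)(U)-\kappa_1(u)\big)+c_n\int_{-\infty}^{2K}\frac{e^t\,dt}{\kappa(t)}\int\Big(v+\frac{v^2}b\Big)(U)\,dx.$$
We have $\kappa\ge\eps s_0$ and $v+v^2/b\le C_\eps e^{3t/4}\one_{t>0}$. The last term is therefore at most $C_\eps\mathcal E(0)$.

\smallskip
\noindent\textit{The upper edge.} Write $(v+b)(U)-\kappa_1(u)=g-f$, with
$$g=\ell(L)-\kappa_1(u),\qquad f=\ell(L)-(v+b)(U).$$
Then $0\le g\le(L-u+\eps)\one_{u<L}$. On the set $S=\{U>L-2K\}$ we have $f\ge\eps s_1(U)$. Now split $\psi=\psi_0+\psi_1$ with $\psi_0=\one_S\psi$. This splitting commutes with $f$, and
$$\langle g\psi,\psi\rangle\le\langle(g+g^2/\eps)\psi_0,\psi_0\rangle+\langle(g+\eps)\psi_1,\psi_1\rangle.$$
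By \eqref{bs}, the first component contributes to $\nu(g-f)$ at most
$$c_n\int\Big(g+\frac{g^2}\eps\Big)e^u\,du\int_S\frac{dx}f\le C_\eps\,c_ne^L\int_Se^{(U-L)_+/2}dx\le C_\eps\mathcal E(L).$$
Outside $S$ we have $(v+b)(U)\le[U]_0^{L-2K}+2\eps$, while $\kappa_1(u)\ge[u]_{2K}^L$. The second component thus contributes at most $\nu\big([U]_0^{L-2K}-[u]_{2K}^L+3\eps\big)$.
\end{proof}

The next two lemmas concern the operator
$$X_a=[U-a]_K^{L-K}-[u-a]_{2K}^L.$$

\begin{lemma}[shifting a band]\label{shift}
For each fixed $E\in[0,K]$,
$$\nu\Big([U-a-E]_0^{L-2K}-[u-a-E]_{2K}^L+3\eps\Big)\le e^E\,\nu(X_a-E+4\eps)+o(1)\,\mathcal E(a).$$
\end{lemma}

\begin{proof}
Set $f=[U-a]_K^{L-K}-K$ and $g(t)=L-[t]_{2K}^L$. Both take values in $[0,L-2K]$. Let $\Lambda=L-K+E-3\eps$. Since $[U-a-E]_0^{L-2K}\le[U-a]_K^{L-K}-E$, the left-hand side is at most $\nu\big(f+g(u-a-E)-\Lambda\big)$. Also,
$$X_a-E+4\eps=f+g(u-a)-(\Lambda-\eps).$$

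For $s>L-2K$ define
$$w_s=\frac f{s-f},\qquad\gamma_s=\Big(\frac g{s-g}\Big)^{1/2}.$$
The Birman--Schwinger principle and the identity $s(s-f)^{-1}=1+w_s$ give
$$\nu(f+g-s)=\nu\big(g^{1/2}(s-f)^{-1}g^{1/2}-1\big)=\nu\big(g^{1/2}w_sg^{1/2}-(s-g)\big)=\nu(\gamma_sw_s\gamma_s-1).$$

Let $\delta=\eps/L$. Apply Corollary \ref{qual} to $\gamma_\Lambda$ and $w_\Lambda$, with a continuous $F$ such that $\one_{[1,\infty)}\le F\le\one_{(1-\delta,\infty)}$. We have $w_\Lambda\le L\one_{U>a}$, and so $c_ne^a\int w_\Lambda\le L\mathcal E(a)$. Hence
$$\nu\big(f+g(u-a-E)-\Lambda\big)\le e^E\,\nu\big(\gamma_\Lambda w_\Lambda\gamma_\Lambda-(1-\delta)\big)+o(1)\,\mathcal E(a),$$
where $\gamma_\Lambda$ is evaluated at $u-a$.

Finally, $w_\Lambda\le(1-\delta)w_{\Lambda-\eps}$ and $\gamma_\Lambda\le\gamma_{\Lambda-\eps}$. The eigenvalues of $\gamma w\gamma$ are monotone in $w$. They are also monotone in $\gamma$, because the nonzero ones are those of $w^{1/2}\gamma^2w^{1/2}$. The last count is therefore at most $\nu\big(f+g(u-a)-(\Lambda-\eps)\big)$.
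\end{proof}

\begin{lemma}[the mean of a band]\label{mean}
One has
$$\tr(X_a+5\eps)_+\le\big(1+C\eps+o(1)\big)\Big(\tau\big((a,a+L]\big)+\mathcal E(a+L)\Big).$$
\end{lemma}

\begin{proof}
Write $X_a=Y+Z$ with $Y=[U-a]_K^{L-K}$ and $Z=-[u-a]_{2K}^L$. Let $A=e^{Y/2}e^{Z/2}$, and let $s_j(A)$ be its singular values, defined by the min-max principle.

Segal's lemma \cite[Theorem X.57]{RS} states that $\|e^{Y+Z}\|\le\|e^{Y/2}e^Ze^{Y/2}\|$ for bounded self-adjoint operators. Apply it in the $j$-th exterior power. It shows that the sum of the $j$ largest min-max values of $X_a$ is at most $\sum_{i\le j}\log s_i(A)^2$. Consequently,
$$\tr(X_a+5\eps)_+\le\sum_j\log_+\big(e^{5\eps}s_j(A)^2\big).$$

Put $f=e^{Y/2}-e^{K/2}$ and $\gamma(t)=e^{-[t]_{2K}^L/2}-e^{-L/2}$. Then
$$\|A-f\gamma(u-a)\|=\|e^{K/2}e^{Z/2}+e^{-L/2}f\|\le2e^{-K/2}=\eps/5.$$
Whenever $s_j(A)\ge1/2$, it follows that $s_j(A)^2\le e^\eps s_j(f\gamma(u-a))^2$. With $w=e^{6\eps}f^2$ and the notation of Corollary \ref{qual}, we have shown that
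$$\tr(X_a+5\eps)_+\le\tr\log_+A_a.$$

Let $m=c_ne^a\int w$ and $T=(1+L)/\eps$. For $0\le t\le T$ we have
$$\gamma(u-a-t)^2\le e^t\gamma_*^2,\qquad\gamma_*^2:=\min(1,e^{a-u})\,\one_{u<a+L+T}.$$
Let $\beta_j$ be the eigenvalues of $w^{1/2}\gamma_*^2w^{1/2}$. Their sum is $(1+L+T)m$. By Corollary \ref{qual},
$$\tr\log_+A_a\le e^{-t}\sum_j\log_+(e^t\beta_j)+o(1)\,m.$$
We average over $t\in[0,T]$ and use $\int_\R e^{-t}\log_+(e^t\beta)\,dt=\beta$. This yields
$$\tr\log_+A_a\le\big(1+\eps+o(1)\big)m.$$
Since $f^2\le\min(e^{U-a},e^L)\one_{U>a}$, we have $m\le e^{6\eps}\big(\tau((a,a+L])+\mathcal E(a+L)\big)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmclr}]
Weyl's law gives $R_n\ge1$. For the converse, note that $\int_\R\mathcal E(a)\,da=8W$. We can therefore choose $\mathcal A=a_0+L\mathbb Z$ so that
$$\sum_{a\in\mathcal A}\mathcal E(a)\le\frac{8W}L.$$

Let $E$ be one of the finitely many numbers $j\eps\in[0,K]$, with $j$ an integer. Apply Lemma \ref{bands} to $\mathcal A+E$, and then Lemma \ref{shift}. Since $\mathcal E(a+E)\le e^{K/4}\mathcal E(a)$, we get
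$$e^{-E}N(\vartheta V)\le\sum_{a\in\mathcal A}\nu(X_a-E+4\eps)+\Big(\frac{C_\eps}L+o(1)\Big)W.$$
Multiply by $\eps$ and sum over these values of $E$. We have
$$\sum_E\eps e^{-E}\ge1-e^{-K},\qquad\sum_E\eps\,\one_{y+4\eps>E}\le(y+5\eps)_+.$$
Together with Lemma \ref{mean}, this gives
\begin{align*}
(1-e^{-K})N(\vartheta V)&\le\sum_{a\in\mathcal A}\tr(X_a+5\eps)_++\Big(\frac{C_\eps}L+o(1)\Big)W\\
&\le\Big(1+C\eps+\frac{C_\eps}L+o(1)\Big)W.
\end{align*}
As $\vartheta^{-n/2}\le1+C\eps$, we conclude that
$$\limsup_{n\to\infty}R_n\le1+C\eps+\frac{C_\eps}L.$$
Now let $L\to\infty$, and then $\eps\to0$.

For the last assertion, extend $\rho$ by zero and observe that $N(\lambda\rho)\ge k$ for every $\lambda>\lambda_k(\rho,1)$.
\end{proof}

\begin{cor}\label{lt}
There is a sequence $\eps_n\to0$ such that, for every $n\ge3$, every $\gamma\ge0$ and every $V\ge0$, the negative eigenvalues $E_j$ of $-\Delta-V$ satisfy
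$$\sum_j|E_j|^\gamma\le\frac{1+\eps_n}{(2\pi)^n}\iint\big(V(x)-|\xi|^2\big)_+^\gamma\,dx\,d\xi.$$
\end{cor}

\begin{proof}
The case $\gamma=0$ is Theorem \ref{thmclr}. For $\gamma>0$, the sum is at most $\gamma\int_0^\infty E^{\gamma-1}N((V-E)_+)\,dE$. Apply Theorem \ref{thmclr} under the integral.
\end{proof}

\section{Bounding the eigenvalues from above}\label{above}

In this section $0<\rho\le1$ on $\Omega$, and $w$ is the extension of $\rho$ by zero. Thus $\int w^2\le\int w$.

Let $\alpha$ be bounded, real and compactly supported, and let $p=(\lambda-\xi\cdot\eta)\alpha(\xi)\alpha(\eta)$. If $\psi$ is the function whose unitary Fourier transform is $\alpha\phi$, then
$$\langle B[p]\phi,\phi\rangle=\int_\Omega\big(\lambda|\psi|^2-|\nabla\psi|^2\big)\rho.$$
The min-max principle therefore gives
\begin{equation}\label{rank}
\nu(B[p])\le k\qquad\text{if }\lambda=\mu_k(\rho,\rho).
\end{equation}
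Moreover, $B[p]$ is a difference of nonnegative trace class operators, and its trace is the integral of its kernel over the diagonal.

\subsection{An explicit dimension-free bound}

\begin{thm}\label{explicit}
For every $n\ge2$, every $\rho\le1$ and every $k\ge0$,
$$c_n\,\mu_k(\rho,\rho)^{n/2}\int_\Omega\rho\le\frac{3(n+2)}{n+4}\,k.$$
\end{thm}

\begin{proof}
We may assume that $\mu_k(\rho,\rho)>0$, and scale so that it equals $1$. Let $W=c_n\int\rho$, and let $Q=B[p]$ with $\lambda=1$ and $\alpha=\one_\B$. Then $\tr Q=\frac2{n+2}W$. By \eqref{rank} and the Cauchy--Schwarz inequality,
\begin{equation}\label{cs}
(\tr Q)^2\le k\,\|Q\|_\HS^2.
\end{equation}

Take $q=2he_1$ with $0\le h\le1$. By symmetry, the integral in \eqref{plancherel} is
$$J(h)=2\int_{\xi\in\B,\ \xi_1\ge h}\big(1-|\xi|^2+2h\xi_1\big)^2d\xi.$$
Put $m=n-1$ and $c(x)=\sqrt{1-x^2}$. Integrating first over the slices $\xi_1=x$, and then by parts, we find
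\begin{align*}
\frac{m+2}{8\omega_m}J(h)&=\frac2{m+4}\int_h^1c^{m+4}+2h\int_h^1xc^{m+2}+(m+2)h^2\int_h^1x^2c^m\\
&=2\int_h^1x^2c^{m+2}+h^2\int_h^1c^{m+2}+h^3c(h)^{m+2}.
\end{align*}
The second term is at most $\int_h^1x^2c^{m+2}$. Since $c$ is decreasing, the third is at most $3\int_0^hx^2c^{m+2}$. Hence
$$J(h)\le\frac32J(0)=\frac{12\,\omega_n}{(n+2)(n+4)}.$$
Thus $\|Q\|_\HS^2\le\frac{12}{(n+2)(n+4)}W$, and \eqref{cs} gives the result.
\end{proof}

\begin{rem}
For $n=2$ the constant above equals Kr\"oger's. However, the inequality $J(h)\le\frac32J(0)$ is strict for every $h\in[0,1]$. So Kr\"oger's constant is not optimal in the plane either.
\end{rem}

\subsection{The asymptotically sharp bound}

\begin{thm}\label{neumann}
For every $n\ge2$, every $\rho\le1$ and every $k\ge0$,
$$c_n\,\mu_k(\rho,\rho)^{n/2}\int_\Omega\rho\le\big(1+Cn^{-1/4}\big)k.$$
In particular, $c_n|\Omega|\,\mu_k(\Omega)^{n/2}\le(1+Cn^{-1/4})k$.
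\end{thm}

\begin{proof}
By Theorem \ref{explicit} we may assume that $n$ is large. We may also assume that $\mu_k(\rho,\rho)>0$, and scale so that $\mu_k(\rho,\rho)=\lambda:=1-1/n$. Put
$$W=c_n\lambda^{n/2}\int\rho,\qquad\theta=n^{-1/4},\qquad\theta_t=\theta e^{t/4}.$$
Choose a smooth function $0\le\alpha\le1$, supported in $\B$, equal to $1$ where $|\xi|^2\le\lambda$, and with $|\nabla\alpha|\le Cn$. Define
$$p^s(\xi,\eta)=\frac n2\big(\lambda e^{-2s/n}-\xi\cdot\eta\big)\alpha(\xi)\alpha(\eta),\qquad Q_{s,t}=B[(p^s)_t],\qquad Q_t=Q_{t,t}.$$
For $s\ge0$, the function $p^s$ is $C(1+s)$-admissible. Moreover,
$$(p^t)_t=\frac n2e^{-2t/n}(\lambda-\xi\cdot\eta)\,\alpha_t(\xi)\alpha_t(\eta),$$
so $\nu(Q_t)\le k$ by \eqref{rank}. Finally, since $0\le\alpha_t(D)w\,\alpha_t(D)\le1$, we have
$$-1\le\partial_sQ_{s,t}\le0\qquad(s\ge0).$$

For $t\ge0$ set
$$F_t(y)=\theta_t\,\Phi\Big(\frac y{\theta_t}-1\Big),\qquad G(t)=\tr F_t(Q_t).$$
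The function $F_t$ vanishes for $y\le0$. By \eqref{Phi} it satisfies
$$0\le F_t'\le1,\qquad|F_t''|\le\frac C{\theta_t},\qquad\partial_tF_t\ge-\frac{\theta_t}4,\qquad y_+-\theta_t\le F_t(y)\le y_+.$$
The derivative $G'(t)$ is the sum of three terms.
\begin{itemize}
\item The dilation contributes at least $G(t)-C\theta(1+t)^2e^{3t/4}W$, by Proposition \ref{homog}.
\item The variation of $s$ contributes $\tr\big(F_t'(Q_t)\,\partial_sQ_{s,t}\big)\ge-k$.
\item The variation of $F_t$ contributes at least $-k\theta_t/4$.
\end{itemize}
Therefore
$$\big(e^{-t}G(t)\big)'\ge-ke^{-t}-\frac{k\theta}4e^{-3t/4}-C\theta(1+t)^2e^{-t/4}W.$$
By Lemma \ref{lens},
$$G(t)\le\sqrt k\,\|Q_t\|_\HS\le C(1+t)e^{t/2}\sqrt{kW},$$
so $e^{-t}G(t)\to0$ as $t\to\infty$. Integrating over $[0,\infty)$, we obtain
$$G(0)\le(1+\theta)k+C\theta W.$$

On the other hand, let $\Pi$ be the projection onto the frequencies $|\xi|^2\le\lambda$. Then
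$$G(0)+\theta k\ge\tr(Q_0)_+\ge\tr(\Pi Q_0\Pi)=\frac{\int\rho}{(2\pi)^n}\int\frac n2\big(\lambda-|\xi|^2\big)_+d\xi=\frac{n\lambda}{n+2}\,W.$$
The last two inequalities give $(1-C\theta)W\le(1+2\theta)k$.
\end{proof}

\section{Extremal eigenvalues}\label{extremal}

Let $\lambda_k^*(n)$ be the infimum of $\lambda_k(\Omega)$, and $\mu_k^*(n)$ the supremum of $\mu_k(\Omega)$, over the open sets $\Omega\subset\R^n$ of volume $1$. Colbois and El Soufi \cite{CE1} studied these sequences, and related P\'olya's conjecture to their growth as $k\to\infty$. Our results determine this growth up to a factor which tends to $1$ with the dimension.

\begin{cor}
For every $n\ge2$,
\begin{gather*}
\frac1{1+Cn^{-1/4}}\le\inf_{k\ge1}\frac{c_n\lambda_k^*(n)^{n/2}}k\le\limsup_{k\to\infty}\frac{c_n\lambda_k^*(n)^{n/2}}k\le1,\\
1\le\liminf_{k\to\infty}\frac{c_n\mu_k^*(n)^{n/2}}k\le\sup_{k\ge1}\frac{c_n\mu_k^*(n)^{n/2}}k\le1+Cn^{-1/4}.
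\end{gather*}
\end{cor}

\begin{proof}
The bounds involving $C$ are Theorems \ref{dirichlet} and \ref{neumann}. The others follow from Weyl's law for the unit cube.
\end{proof}

Thus, for large $k$, no domain improves on the $k$-th eigenvalue of the cube by more than a factor $1+Cn^{-5/4}$, under either boundary condition.

\section{Examples}\label{examples}

By Weyl's law, the limiting constant $1$ cannot be lowered in any of Theorems \ref{dirichlet}, \ref{thmclr} and \ref{neumann}. P\'olya's conjecture predicts that the error terms in \eqref{introD} and \eqref{introN} are unnecessary. For general densities, the error term cannot be removed.

\begin{ex}[Glaser, Grosse and Martin \cite{GGM}]
Let $V=4s(1+|x|^2)^{-2}$. By stereographic projection, $N(V)$ is the number of eigenvalues below $s$ of the conformal Laplacian of the unit sphere $\mathbb S^n$. These eigenvalues are $y(y-1)$, where $y=l+n/2$ and $l=0,1,\dots$ Moreover, $c_n\int V^{n/2}=2s^{n/2}/n!$. Letting $s$ decrease to $y(y-1)$, we get
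$$R_n\ge\frac{y\,(l+1)(l+2)\cdots(l+n-1)}{\big(y(y-1)\big)^{n/2}}.$$
Choosing $y=n^2/6+O(1)$ gives
$$R_n\ge1+\frac3{2n}+O(n^{-2}).$$
Hence the convergence in Theorem \ref{thmclr} cannot be faster than $1/n$. We have not tried to extract a rate from its proof.
\end{ex}

\end{document}
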